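\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Finiteness properties of lattices in products]{Finiteness properties of lattices in products \\ of trees and of locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in a product of locally compact groups whose projection to any $k$ of the factors has cocompact closure. We prove that $\Gamma$ is of type $F_k$ if and only if all the factors are of type $C_k$. For products of trees, we show that the condition on the projections is also necessary: a lattice is of type $F_k$, or of type $FP_k$ over a nonzero ring, exactly when it acts cocompactly on every product of at most $k$ of the trees. This determines the finiteness length of all such lattices, with no arithmeticity or irreducibility assumption.
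\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A cocompact lattice inherits the finiteness properties of its ambient group, but a non-uniform lattice need not. Recall that a group $\Gamma$ is of {\it type $F_k$} if it has a classifying space with finite $k$-skeleton, and of {\it type $FP_k$} over a commutative ring $\Lambda$ if the trivial $\Lambda\Gamma$-module $\Lambda$ has a projective resolution which is finitely generated in degrees at most $k$. Types $F_1$ and $F_2$ amount to finite generation and finite presentability. The {\it finiteness length} of $\Gamma$ is the supremum of the integers $k$ for which $\Gamma$ is of type $F_k$.

For arithmetic lattices over function fields, the study of this invariant began with H. Nagao's discovery that $\SL_2(\mathbb F_q[t])$ is not finitely generated \cite{Na59}. U. Stuhler then proved that $\SL_2(\mathcal O_S)$, which is a lattice in a product of $|S|$ trees, has finiteness length $|S|-1$ \cite{St80}. The final result in this direction is the Rank Theorem of K.-U. Bux, R. K\"ohl and S. Witzel \cite{BKW13}, whose upper bound is due to Bux and K. Wortman \cite{BW07}. It computes the finiteness length of all $S$-arithmetic subgroups of isotropic simple groups, by means of reduction theory.

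No reduction theory is available for general lattices, and the problem of understanding their finiteness properties was raised by B. Farb, G.C. Hruska and A. Thomas \cite[Section 6.3]{FHT11}. Non-uniform tree lattices are never finitely generated \cite{BL01}. More generally, G. Gandini proved that a non-uniform lattice on a locally finite contractible complex of dimension $n$ is not of type $FP_n$ over $\mathbb Z$ \cite[Theorem 3.2]{Ga12}. He observed that this bound is not always attained, and stated as an open problem the calculation of the homological finiteness length of non-uniform lattices on CAT(0) polyhedral complexes. On the positive side, finite generation of irreducible lattices in products of sufficiently transitive groups of tree automorphisms is treated in \cite{TW10}.

In this paper, we solve this problem for all lattices in products of trees. The answer parallels the theory of subdirect products of discrete groups. There, virtual surjection to pairs of finitely presented factors implies finite presentability \cite{BHMS13}, and virtual surjection to $k$-tuples is necessary for type $FP_k$ when the subdirect product is full and the factors are non-abelian free groups \cite{Ko10}. The assertion that virtual surjection to $k$-tuples of factors of type $F_k$ implies type $F_k$, for $k\geq 2$, is B. Kuckuck's virtual surjection conjecture \cite{Ku14} (see also \cite{Ku26}). Our first result is the counterpart of this assertion for lattices.

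To state it, we introduce some terminology. Let $G=G_1\times\dots\times G_n$ be a product of locally compact second countable (l.c.s.c.) groups and $\Gamma<G$ be a lattice. For $I\subset[n]:=\{1,\dots,n\}$, we put $G_I=\prod_{i\in I}G_i$ and let $\Gamma_I$ be the closure of the projection of $\Gamma$ to $G_I$. We call $\Gamma$ {\it $k$-cocompact} if $G_I/\Gamma_I$ is compact whenever $|I|\leq k$. The locally compact versions of $F_k$ and $FP_k$ are the compactness properties $C_k$ and $CP_k$ of H. Abels and A. Tiemeyer \cite{AT97}, which are recalled in Section \ref{sec3}. Types $C_1$ and $C_2$ amount to compact generation and compact presentability. A group acting properly and cocompactly on a locally finite contractible complex is of type $C_k$ for all $k$.

\begin{main}\label{A}
Let $\Gamma$ be a lattice in a product of l.c.s.c.\ groups $G=G_1\times\dots\times G_n$. Assume that $\Gamma$ is $k$-cocompact, for some $k\geq 1$.

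Then $\Gamma$ is of type $F_k$ if and only if every $G_i$ is of type $C_k$. Likewise, over any nonzero commutative ring, $\Gamma$ is of type $FP_k$ if and only if every $G_i$ is of type $CP_k$.
\end{main}

The two customary notions of irreducibility, namely density of the projections to single factors and to all proper subproducts, imply the hypothesis for $k=1$ and $k=n-1$, respectively. The point of Theorem \ref{A} is that it covers every value of $k$. In this generality no single factor needs to act ergodically on $G/\Gamma$, and $\Gamma$ need not split into irreducible pieces. For trees, the resulting criterion is exact.

\begin{main}\label{B}
Let $T_1,\dots,T_n$ be locally finite trees whose automorphism groups act cocompactly, and let $\Gamma$ be any lattice in $\Aut(T_1)\times\dots\times\Aut(T_n)$. Let $k\geq 1$ and let $\Lambda$ be a nonzero commutative ring.

Then the following are equivalent:
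\begin{enumerate}
\item $\Gamma$ is of type $F_k$.
\item $\Gamma$ is of type $FP_k$ over $\Lambda$.
\item $\Gamma$ acts cocompactly on $T_I:=\prod_{i\in I}T_i$, for every $I\subset[n]$ with $|I|\leq k$.
\end{enumerate}
\end{main}

Thus, if $\Gamma$ is non-uniform, its finiteness length and all of its homological finiteness lengths are equal to
$$\min\{|I|\mid \Gamma\backslash T_I\text{ is not compact}\}-1.$$
This contains Stuhler's theorem and, for products of trees, sharpens Gandini's bound to an equality. All intermediate values occur for lattices which do not split along the factors.

\begin{mcor}\label{C}
For all $1\leq k<n$, there is a lattice of finiteness length $k$ in a product of $n$ locally finite trees whose projections to the nonempty proper subproducts are all non-discrete.
\end{mcor}

\begin{remark}
We do not calculate finiteness lengths on general polyhedral complexes. When the factors have higher rank, the Rank Theorem shows that $k$-cocompactness is no longer necessary for type $F_k$.
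\end{remark}

We end the introduction by describing the proofs and the ideas that they borrow. A $k$-dimensional cell in a product of $n$ complexes is constant in at least $n-k$ directions, and can be moved along these directions without being distorted. Filling spheres one factor at a time goes back, for arithmetic groups, to M. Bestvina, A. Eskin and K. Wortman \cite{BEW13}. In place of reduction theory, we construct a function on $G/\Gamma$ which is contracted by a random move in any $n-k$ directions. This is a Margulis function, as in \cite{EM04}, and we obtain it without assuming a spectral gap. For the upper bound in Theorem \ref{B} we follow the scheme of \cite{BW07}, and find spheres near an orbit which enclose a point far from that orbit. Our spheres come from generic flats, which make only shallow excursions into the cusps, a device used by E. Leuzinger and R. Young \cite{LY21}.

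\section{Margulis functions for lattices in products}\label{sec2}

In this section we construct the function which will measure depth in $G/\Gamma$.

We first record two standard facts. Let $H$ be a closed subgroup of a l.c.s.c.\ group $L$ such that $L/H$ has an invariant probability measure. Then so does $L'/H$, for every closed subgroup $H<L'<L$ \cite[Lemma 1.6]{Ra72}. Also, by Weil's integration formula, for all compact sets $C\subset L$ and $Y\subset L/H$ there is $c>0$ such that
\begin{equation}\label{weil}
\int_C f(gy)\,dg\leq c\,\|f\|_1,\quad\text{for all $y\in Y$ and all Borel $f:L/H\to[0,\infty]$.}
\end{equation}

\begin{assumption}\label{setting}
For the rest of this section, we work in the following setting:
\begin{itemize}
\item $G=G_1\times\dots\times G_n$, where $G_i$ is a l.c.s.c.\ group generated by a compact symmetric identity neighborhood $B_i$.
\item $\Gamma<G$ is a $k$-cocompact lattice, where $1\leq k<n$. We call $J\subset[n]$ {\it large} if $|J|\geq n-k$.
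\item $X_I=G_I/\Gamma_I$ is endowed with its invariant probability measure $\mu_I$, which is the image of the invariant probability measure $\mu$ of $X=G/\Gamma$.
\item $\nu_i$ is the convolution square of the normalized Haar measure on $B_i$, and $\nu_J=\prod_{i\in J}\nu_i$. For $J\subset I$ and a function $f$ on $X_I$, we let $P_Jf(x)=\int f(sx)\,d\nu_J(s)$.
\end{itemize}
\end{assumption}

Since $G$ contains a lattice, the groups $G_i$ are unimodular. Hence $\nu_J$ is symmetric and has a bounded, compactly supported density. The operators $P_J$ commute with each other and are positive contractions on $L^2$. On any probability measure preserving $G_J$-space, $P_J^m$ converges strongly, as $m\to\infty$, to the projection onto the $G_J$-invariant functions.

\begin{lemma}\label{recur}
Let $\emptyset\neq J\subset I$ be such that $X_{I\setminus J}$ is compact, and let $\varepsilon>0$.

Then there is a compact set $K\subset X_I$ with the following property: for every compact set $Y\subset X_I$, we have $P_J^m\one_{X_I\setminus K}\leq\varepsilon$ everywhere on $Y$, for all large enough $m$.
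\end{lemma}

{\it Proof.} Let $L=G_J\times\Gamma_{I\setminus J}$, which is the closure of $G_J\Gamma_I$ in $G_I$. Then $\Omega=L/\Gamma_I$ is a closed subset of $X_I$ and has an $L$-invariant probability measure. The action of $G_J$ on $\Omega$ is ergodic. Indeed, since $G_J$ is normal, a $G_J$-invariant function lifts to a function on $L$ which is right invariant under the dense subgroup $G_J\Gamma_I$.

Choose a compact set $K_1\subset\Omega$ such that $\varphi=\one_{\Omega\setminus K_1}$ has integral $\alpha<\varepsilon$. Choose a compact set $D\subset G_{I\setminus J}$ with $G_{I\setminus J}=D\Gamma_{I\setminus J}$, and a compact identity neighborhood $U\subset\Gamma_{I\setminus J}$ with normalized Haar measure $dw$. We put $K=DU^{-1}K_1$.

Every $z\in Y$ can be written as $z=ay$, where $a\in D$ and $y$ lies in the compact set $D^{-1}Y\cap\Omega$. If $s\in G_J$ and $w\in U$, then $sz=aw^{-1}(swy)$. Thus $swy\in K_1$ implies $sz\in K$. By \eqref{weil}, there is $c>0$, independent of $z$ and $m$, such that
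$$P_J^m\one_{X_I\setminus K}(z)\leq\iint (P_J^{m-1}\varphi)(swy)\,d\nu_J(s)\,dw\leq\alpha+c\,\|P_J^{m-1}\varphi-\alpha\|_{L^1(\Omega)}.$$
The last term tends to $0$ by ergodicity. \hfill$\blacksquare$

Next, we turn this recurrence property into a bound on operator norms near infinity.

\begin{proposition}\label{norm}
Let $J\subset I$ be such that $X_{I\setminus J}$ is compact, and let $\varepsilon>0$.

Then there is a compact set $C\subset X_I$ such that the operator $P_J^m\one_{X_I\setminus C}$ on $L^2(X_I)$ has norm at most $\varepsilon$, for all large enough $m$.
\end{proposition}

{\it Proof.} We use induction on $|I|$. If $X_I$ is compact, we take $C=X_I$. So assume that it is not. Then $J\neq\emptyset$ and, since $k\geq 1$, we have $|I|\geq 2$. If $J=I$, pick $j\in I$. As $X_{\{j\}}$ is compact and $P_I^m=P_{\{j\}}^mP_{I\setminus\{j\}}^m$, it suffices to treat $I\setminus\{j\}$ in place of $J$. Hence we may assume that there is $l\in I\setminus J$.

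Put $I'=I\setminus\{l\}$ and $P=P_J$, and let $\pi:X_I\to X_{I'}$ be the natural map. The space $X_{I'\setminus J}$ is compact, being a quotient of $X_{I\setminus J}$. By induction, there is a compact set $Y\subset X_{I'}$ such that $\|P^m\one_{X_{I'}\setminus Y}\|\leq\varepsilon/2$ for large $m$. For $f\in L^2(X_I)$, let $\bar f\in L^2(X_{I'})$ be the square root of the conditional expectation of $|f|^2$ given $\pi$. Then $\|\bar f\|_2=\|f\|_2$, and Minkowski's inequality gives $\overline{P^mf}\leq P^m\bar f$ (this is Herz's majorization principle). Therefore, for large $m$,
\begin{equation}\label{base}
\|P^m\one_{X_I\setminus\pi^{-1}(Y)}\|\leq\varepsilon/2.
\end{equation}

It remains to deal with $\pi^{-1}(Y)$. The fiber of $\pi$ over the base point is $(\Gamma_{I'}\times G_l)/\Gamma_I$. All $G_l$-orbits in this fiber are dense, so it equals $G_lK_2$, for any compact set $K_2$ with nonempty interior in the fiber. Since $G_l$ commutes with $G_{I'}$ and $Y$ is compact, there is a compact set $C\subset X_I$ such that $\pi^{-1}(Y)\subset G_lC$. Let $\varepsilon'=(\varepsilon^2/8)^2$. We enlarge $C$ so that it contains the set $K$ provided by Lemma \ref{recur} for $\varepsilon'$, and define
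$$h(x)=\inf\{r\geq 0\mid x\in B_l^rC\}\in\mathbb N\cup\{\infty\}.$$

Let $E=\pi^{-1}(Y)\setminus C$. If $x\in E$, then $1\leq h(x)<\infty$, so $x=tz$ for some $t\in B_l^{h(x)-1}$ and $z\in B_lC$. Since $l\notin J$, we have $sx=tsz$ for every $s\in G_J$. In particular, $sz\in K$ implies $h(sx)<h(x)$. By applying Lemma \ref{recur} to the compact set $B_lC$, we get that for large $m$ the measure $\rho=\nu_J^{*2m}$ satisfies
\begin{equation}\label{down}
\rho(\{s\in G_J\mid h(sx)\geq h(x)\})\leq\varepsilon',\quad\text{for every }x\in E.
\end{equation}
The involution $(x,s)\mapsto(sx,s^{-1})$ preserves $\mu_I\times\rho$. Thus, if $f\in L^2(X_I)$ is supported in $E$, then \eqref{down} and the Cauchy--Schwarz inequality give
\begin{align*}
\|P^mf\|_2^2&\leq\iint|f(x)f(sx)|\,d\rho(s)\,d\mu_I(x)\\
&\leq 2\iint_{\{h(sx)\geq h(x)\}}|f(x)f(sx)|\,d\rho(s)\,d\mu_I(x)\leq 2\sqrt{\varepsilon'}\,\|f\|_2^2.
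\end{align*}
So $\|P^m\one_E\|\leq\varepsilon/2$. Together with \eqref{base}, this proves the proposition. \hfill$\blacksquare$

For $s=(s_i)\in G$ and $J\subset[n]$, let $s_J\in G_J$ be the element with coordinates $s_i$, $i\in J$. We can now construct the desired function. It is essential that the constant in \eqref{all} below does not depend on $\delta$.

\begin{theorem}\label{margulis}
Let $0<\delta\leq 2^{-n-2}$. There are a compactly supported probability measure $\eta=\prod_i\eta_i$ on $G$, a number $t_0\geq 1$, and an integrable, locally bounded Borel function $u:X\to[1,\infty)$ with relatively compact sublevel sets, such that the following holds.

Whenever $t\geq t_0$ and $u(x)\leq t$, we have
\begin{align}
\int u(s_Jx)\,d\eta(s)&\leq 2^{n+3}\,t,&&\text{for every }J\subset[n],\label{all}\\
\int u(s_Jx)\,d\eta(s)&\leq 2^{n+3}\,\delta t,&&\text{for every large }J\subset[n].\label{large}
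\end{align}
\end{theorem}

{\it Proof.} By Proposition \ref{norm}, there are $m\geq 1$ and a compact set $C\subset X$ such that $\|P_J^m\one_{X\setminus C}\|\leq\delta$ for every large $J$. We put $\eta_i=\nu_i^{*m}$ and
$$Q=\sum_{J\text{ large}}P_J^m+\delta\sum_{J\subset[n]}P_J^m,\qquad\lambda=(2^{n+2}\delta)^{-1}\geq 1.$$
Then $\|\lambda Q\one_{X\setminus C}\|\leq 1/2$. As is customary for Markov chains, we consider the series
$$u_0=\sum_{j\geq 0}(\lambda\one_{X\setminus C}\,Q)^j\,\one.$$
It defines a Borel function $u_0:X\to[1,\infty]$ which belongs to $L^2(X)$. Let $\Sigma\subset G$ be the support of $\eta$, a compact symmetric set containing the supports of all $\nu_J^{*m}$. If $x\notin\Sigma^jC$, then the first $j+1$ terms of the series are at least $1$ at $x$, since $Q\one\geq 1$. Thus $u_0$ tends to infinity at infinity. Moreover, $u_0=1+\lambda\one_{X\setminus C}Qu_0$, and hence at every point we have
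$$Qu_0\leq\lambda^{-1}u_0+g,\quad\text{where }g=\one_C\,Qu_0\in L^2(X).$$

Let $u=P_{[n]}u_0$. Then $u\geq 1$ is integrable and tends to infinity at infinity. By \eqref{weil}, $u$ is locally bounded, and the compactly supported function $P_{[n]}g$ is bounded by some $b\geq 1$. Since $P_{[n]}$ commutes with $Q$, we get
$$Qu\leq 2^{n+2}\delta u+b.$$
Put $t_0=b/\delta$. If $t\geq t_0$ and $u(x)\leq t$, then $Qu(x)\leq 2^{n+3}\delta t$. The definition of $Q$ now gives both \eqref{all} and \eqref{large}. \hfill$\blacksquare$

\section{Proof of Theorem \ref{A}}\label{sec3}

We begin with the definition of the compactness properties. A directed family of spaces is {\it essentially $(k-1)$-connected} if for each member there is a later one in which all its spheres of dimension at most $k-1$ become null-homotopic. {\it Essential $(k-1)$-acyclicity} is defined in the same way, using reduced homology. For a compact symmetric identity neighborhood $S\subset G$ and $V\subset G$, the Rips complex $R_S(V)$ has as simplices the nonempty finite sets $\tau\subset V$ with $\tau\tau^{-1}\subset S$.

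The group $G$ is of type $C_k$ (respectively, $CP_k$) if and only if the family $\{R_S(G)\}_S$ is essentially $(k-1)$-connected (respectively, acyclic). By Brown's criterion, $\Gamma$ is of type $F_k$ (respectively, $FP_k$) if and only if the same holds for $\{R_S(\Gamma)\}_S$. For these facts, see \cite{Br87,AT97,HW22}.

We will use a product version of these complexes. From now on, $S=S_1\times\dots\times S_n$, where $S_i\subset G_i$ is a compact symmetric identity neighborhood. A {\it box} is a set $\sigma=\sigma_1\times\dots\times\sigma_n$, where $\sigma_i$ is a simplex of $R_{S_i}(G_i)$. We identify it with the corresponding product of simplices. For $V\subset G$, let $Z_S(V)$ be the cell complex formed by the boxes with all vertices in $V$. Thus $Z_S(G)=\prod_iR_{S_i}(G_i)$, with the CW topology.

\begin{lemma}\label{compare}
Let $G=G_1\times\dots\times G_n$ be a product of l.c.s.c.\ groups, $H<G$ a closed subgroup and $k\geq 1$. Let $C$ range over the compact subsets of $G$ containing the identity.

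Then $\{Z_S(CH)\}_{S,C}$ is essentially $(k-1)$-connected (respectively, acyclic) if and only if $\{R_S(H)\}_S$ is.
\end{lemma}

{\it Proof.} We replace the complexes by their posets of cells, and use that comparable order preserving maps are homotopic. Given $C$, choose a retraction $\rho:CH\to H$ with $g\in C\rho(g)$ for all $g$. Then $\alpha(\sigma)=\rho(\sigma)$ defines a map $Z_S(CH)\to R_{S'}(H)$, whenever $S'\supset C^{-1}SC$. In the other direction, let $\beta(\tau)$ be the smallest product set containing $\tau$. This defines a map $R_S(H)\to Z_S(SH)$. We have $\tau\subset\alpha\beta(\tau)$ and $\sigma\subset\beta(\sigma\cup\rho(\sigma))\supset\beta\alpha(\sigma)$. So both compositions are homotopic to inclusions in sufficiently large members of the families. \hfill$\blacksquare$

In particular, taking $H=G$ shows that $G$ is of type $C_k$ (or $CP_k$) exactly when all the $G_i$ are.

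For the next two results we place ourselves in the setting of Assumption \ref{setting}. We define the following constants, which depend only on $n$ and $k$:
$$M_0=2^n,\quad M_q=2^{n+1}qM_{q-1},\quad M=M_k,\quad A=2^{2n+5}M,\quad\delta=\frac{1}{2A^{k+1}}.$$
Let $\eta$, $t_0$ and $u$ be given by Theorem \ref{margulis} for this $\delta$. We view $u$ as a function on $G$. For $S$ containing the support of $\eta$, we denote
$$Z_S^t=Z_S(\{g\in G\mid u(g)\leq t\}).$$
Since $u$ is locally bounded and has relatively compact sublevel sets in $X$, the families $\{Z_S^t\}_{S,t}$ and $\{Z_S(C\Gamma)\}_{S,C}$ are cofinal in each other.

We first show how a single random element of $G$ lowers a disc which has boundedly many vertices.

\begin{lemma}\label{local}
Let $t\geq t_0/\delta$ and let $V\subset G$ satisfy $|V|\leq M$ and $u\leq t$ on $V$. Then there is a set $V\subset V^+\subset SV$ with $|V^+|\leq 2^n|V|$ and $u\leq At$ on $V^+$, such that the following holds.

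For $0\leq q\leq k$, every map $(D^q,\partial D^q)\to(Z_S(V),Z_S(V)\cap Z_S^{\delta t})$ is homotopic relative to $\partial D^q$, inside $Z_S(V^+)$, to a map with values in $Z_S^{A\delta t}$.
\end{lemma}

{\it Proof.} Let $V_0=\{v\in V\mid u(v)\leq\delta t\}$. Consider the following conditions on $s\in G$:
\begin{enumerate}
\item[(a)] $u(s_Jv)\leq At$, for all $v\in V$ and $J\subset[n]$.
\item[(b)] $u(s_Jv)\leq A\delta t$, for all $v\in V_0$ and $J\subset[n]$.
\item[(c)] $u(s_Jv)\leq A\delta t$, for all $v\in V$ and all large $J\subset[n]$.
\end{enumerate}
These are at most $3\cdot 2^nM$ inequalities. By \eqref{all}, \eqref{large} and Markov's inequality, each of them fails with $\eta$-probability at most $2^{n+3}/A=2^{-n-2}/M$. So some $s\in S$ satisfies all of them. We put $V^+=\{s_Jv\mid v\in V,\ J\subset[n]\}$.

Let $K_0=Z_S(V_0)$ and let $K$ be the union of $K_0$ and the $k$-skeleton of $Z_S(V)$. By cellular approximation, we may assume that the given map takes values in $K$. For a box $\sigma$ of $K$, define
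$$F_\sigma=\{a\in[0,1]^n\mid a_i=0\text{ whenever }|\sigma_i|>1\}.$$
If $\sigma\subset K_0$, let $L_\sigma=F_\sigma$. Otherwise, let $L_\sigma$ be the set of $a\in F_\sigma$ which have at least $n-k$ coordinates equal to $1$. In the second case $\dim\sigma\leq k$, so the cube $F_\sigma$ has dimension at least $n-k$. Hence $L_\sigma$ is a nonempty union of faces of $F_\sigma$, all containing the vertex with the largest number of coordinates equal to $1$. Thus $L_\sigma$ is always contractible. Note also that if $\tau$ is a face of $\sigma$, then $F_\tau\supset F_\sigma$ and $L_\tau\supset L_\sigma$.

Consider the subcomplexes
$$K^+=\bigcup_\sigma\sigma\times F_\sigma\quad\text{and}\quad W=\bigcup_\sigma\sigma\times L_\sigma$$
of $K\times[0,1]^n$. One obtains $K^+$ from $W$ by attaching the products $\sigma\times F_\sigma$ along $(\partial\sigma\times F_\sigma)\cup(\sigma\times L_\sigma)$, in order of increasing $\dim\sigma$. Since $L_\sigma$ is a deformation retract of $F_\sigma$, it follows that $K^+$ strongly deformation retracts onto $W$. As $K_0\times\{0\}\subset W$, our map into $K=K\times\{0\}$ is homotopic in $K^+$, relative to $\partial D^q$, to a map into $W$.

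Finally, we define $\psi:K^+\to Z_S(V^+)$ as follows. If $a_i=0$, the $i$-th coordinate of $\psi(x,a)$ is $x_i$. If $a_i>0$, then $x_i$ is a vertex of $R_{S_i}(G_i)$, and the $i$-th coordinate of $\psi(x,a)$ is $(1-a_i)x_i+a_i(s_ix_i)$. The map $\psi$ is continuous and is the identity on $K$. For a face $F$ of $F_\sigma$, it sends $\sigma\times F$ into the box with vertices $s_Jv$, where $v$ is a vertex of $\sigma$ and $\one_J$ is a vertex of $F$. Therefore (b) and (c) imply that $\psi(W)\subset Z_S^{A\delta t}$. Composing the homotopy with $\psi$ finishes the proof. \hfill$\blacksquare$

Applying Lemma \ref{local} one cell at a time gives the main technical result of the paper.

\begin{theorem}\label{push}
Assume that $S$ contains the support of $\eta$, and let $R\geq t_0$. Let $(N,N_0)$ be a finite CW pair with $\dim N\leq k$ and let $f:(N,N_0)\to(Z_S(G),Z_S^R)$ be a continuous map.

Then $f$ is homotopic, relative to $N_0$, to a map with values in $Z_S^{R/\delta}$. Moreover, if $f(N)\subset Z_S(V)$ and $u\leq r$ on $V$, where $r\geq 1$, then the homotopy can be taken inside $Z_S(S^{(k+1)\lceil\log_2r\rceil}V)$.
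\end{theorem}

{\it Proof.} Since $f(N)$ lies in a finite subcomplex, we can always find $V$ and $r$ as in the statement, with $V$ finite. It suffices to show that if $r\geq R/\delta$, then $f$ is homotopic relative to $N_0$, inside $Z_S(S^{k+1}V)$, to a map into $Z_S^{r/2}$. The theorem then follows by repeating this at most $\lceil\log_2r\rceil$ times.

Let $K$ be the union of $Z_S(V)\cap Z_S^R$ and the $k$-skeleton of $Z_S(V)$. By cellular approximation, we may assume that $f(N)\subset K$. We will construct a homotopy $H:K\times[0,1]\to Z_S(G)$ which starts at the inclusion and is stationary on $K\cap Z_S^R$. Along with it, for each box $\sigma$ of $K$ of dimension $q\leq k$, we will construct a set $V_\sigma$ containing the vertices of $\sigma$ such that
\begin{enumerate}
\item[(i)] $|V_\sigma|\leq M_q$, $V_\sigma\subset S^{q+1}V$ and $u\leq A^{q+1}r$ on $V_\sigma$.
\item[(ii)] $H(\sigma\times[0,1])\subset Z_S(V_\sigma)$ and $H(\sigma\times\{1\})\subset Z_S^{\delta A^{q+1}r}$.
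\end{enumerate}
Since $\delta A^{k+1}=1/2$ and $R\leq\delta r$, this will complete the proof.

We use induction on $q$. If $\sigma\subset Z_S^R$, we let $V_\sigma$ be its vertex set, which has at most $2^q$ elements. Otherwise, let $V'$ be the union of the sets $V_\tau$ over the codimension one faces $\tau$ of $\sigma$, or let $V'=\sigma$ if $q=0$. A product of simplices of dimension $q\geq 1$ has at most $2q$ such faces. So in either case $2^n|V'|\leq M_q$, $V'\subset S^qV$, and $u\leq t:=A^qr$ on $V'$. Note that $\delta t\geq R\geq t_0$.

The map $H$ is already defined on the $q$-disc $(\sigma\times\{0\})\cup(\partial\sigma\times[0,1])$. It sends this disc into $Z_S(V')$ and its boundary $\partial\sigma\times\{1\}$ into $Z_S^{\delta t}$. Lemma \ref{local} provides a homotopy relative to the boundary, which is the same as an extension of $H$ to $\sigma\times[0,1]$. With $V_\sigma=(V')^+$, conditions (i) and (ii) hold. \hfill$\blacksquare$

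\subsection*{Proof of Theorem \ref{A}}
If $k\geq n$, then $G=C\Gamma$ for a compact set $C$, and Lemma \ref{compare} gives the conclusion. So let $k<n$. Each of the finiteness conditions in the statement implies that $G$ is compactly generated. Indeed, $CP_1$ is equivalent to compact generation. If $\Gamma$ is of type $FP_1$, then it is finitely generated, and so lies in a compactly generated open subgroup of $G$, which has finite index because $\Gamma$ is a lattice. We may therefore work under Assumption \ref{setting}. By Lemma \ref{compare}, we need to show that $\{Z_S^R\}_{S,R}$ is essentially $(k-1)$-connected (or acyclic) if and only if $\{Z_S(G)\}_S$ is. We only consider $S$ containing the support of $\eta$ and $R\geq t_0$.

Suppose that all spheres of dimension at most $k-1$ in $Z_S(G)$ are null-homotopic in $Z_{S'}(G)$. If such a sphere lies in $Z_S^R$, then Theorem \ref{push}, applied to a filling disc, shows that it is null-homotopic in $Z_{S'}^{R/\delta}$. Conversely, by Theorem \ref{push} with $N_0=\emptyset$, every sphere of dimension at most $k-1$ in $Z_S(G)$ is homotopic to a sphere in $Z_S^{t_0/\delta}$. If all of the latter are null-homotopic in $Z_{S'}^{R'}$, then all of the former are null-homotopic in $Z_{S'}(G)$.

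The homological statement is proved in the same way. In the first direction, we take for $N$ a finite subcomplex of dimension at most $k$ supporting a filling chain, and put $N_0=N\cap Z_{S'}^R$. In the second, we take for $N$ the support of a cycle. \hfill$\blacksquare$

\section{Proof of Theorem \ref{B} and Corollary \ref{C}}

Let $G_i=\Aut(T_i)$. Since $G_I$ acts properly and cocompactly on $T_I$, the space $G_I/\Gamma_I$ is compact if and only if $\Gamma$ acts cocompactly on $T_I$. Every $G_i$ is of type $C_k$, so Theorem \ref{A} shows that (3) implies (1) in Theorem \ref{B}. It is clear that (1) implies (2). The remaining implication is a consequence of the next result, applied to a set $I$ of the smallest possible size.

\begin{theorem}\label{upper}
Let $\Gamma$ be as in Theorem \ref{B} and let $k\geq 0$. Assume that $\Gamma$ is $k$-cocompact, but does not act cocompactly on $T_I$, for some $I\subset[n]$ with $|I|=k+1$.

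Then $\Gamma$ is not of type $FP_{k+1}$ over any nonzero commutative ring $\Lambda$.
\end{theorem}

{\it Proof.} For $i\in I$ the tree $T_i$ is unbounded, since $\Gamma$ is cocompact on $T_{I\setminus\{i\}}$. As $G_i$ acts cocompactly, it contains a hyperbolic element. Let $\ell_i:\mathbb R\to T_i$ be its axis, parametrized by arc length so that $o_i:=\ell_i(0)$ is the midpoint of an edge.

Assume first that $k=0$ and $I=\{i\}$. If $\Gamma$ is of type $FP_1$, then it is finitely generated, and so acts cocompactly on an invariant subtree $T'\subset T_i$. The formula $\varphi(g\Gamma)=\operatorname{dist}(g^{-1}o_i,T')$ defines a continuous function on $G/\Gamma$. Apply Poincar\'e recurrence to the hyperbolic element and to its inverse. We get that, for almost every $g$, the distance to $T'$ does not tend to infinity at either end of the line $g^{-1}\ell_i$. In a tree, this forces the line to lie in $T'$. Hence $\varphi=0$ almost everywhere, and therefore everywhere. So $T'$ contains $G_io_i$, and $\Gamma$ acts cocompactly on $T_i$, a contradiction.

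From now on let $k\geq 1$, so that Assumption \ref{setting} holds. We use the notation of Section \ref{sec3}. Endow $\mathbb R^I$ and $T_I$ with the supremum metrics, and put $\ell=\prod_{i\in I}\ell_i:\mathbb R^I\to T_I$ and $o=\ell(0)$. By cocompactness, there are $D_0>0$ and elements $a_i(j)\in G_i$, for $i\in I$ and $j\in\mathbb Z$, such that $a_i(j)^{-1}o_i$ is within distance $D_0$ of $\ell_i(j)$. The elements $a_i(j+1)a_i(j)^{-1}$ move $o_i$ by at most $2D_0+1$. We can thus fix $S$ which contains all of them, as well as the support of $\eta$. Let $D$ be the maximum of $\operatorname{dist}(so,o)$ over $s\in S$, and put $R=t_0/\delta$.

We claim that for all $S'\supset S$ and $R'\geq R$ the map
\begin{equation}\label{nonzero}
\widetilde H_k(Z_S^R;\Lambda)\to\widetilde H_k(Z_{S'}^{R'};\Lambda)
\end{equation}
is nonzero. By Lemma \ref{compare} and Brown's criterion, this implies the theorem.

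For $i\in I$, extend $g\mapsto g^{-1}o_i$ to a continuous map $R_{S'_i}(G_i)\to T_i$ which sends each simplex into the convex hull of the images of its vertices. Together these give a map $p:Z_{S'}(G)\to T_I$. It sends a box of $Z_S(G)$ with vertex $g$ into the ball of radius $D$ around $g^{-1}o$. Similarly, $p(Z_{S'}^{R'})$ lies within bounded distance of $\Gamma o$. Since $G$ is cocompact on $T_I$ and $\Gamma$ is not, there is $y_0\in G$ such that
$$c:=y_0^{-1}o\notin p(Z_{S'}^{R'}).$$
Let $U<G$ be the stabilizer of $o$. It is an open subgroup, and $y^{-1}o=c$ for all $y\in Uy_0$.

For $j\in\mathbb Z^I$, put $a(j)=(a_i(j_i))_{i\in I}\in G_I$. Let $d$ be a large integer. Since $\mu$ is invariant, the set of $x\in X$ such that $u(a(j)x)>d^{k+2}$ for some $j\in\mathbb Z^I\cap[-d,d]^I$ has measure at most
$$(2d+1)^{k+1}\,d^{-(k+2)}\,\|u\|_1.$$
This tends to $0$ as $d\to\infty$, while the image of $Uy_0$ in $X$ has positive measure. So for every large $d$ there is $y\in Uy_0$ such that
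\begin{equation}\label{shallow}
u(a(j)y)\leq d^{k+2},\quad\text{for all }j\in\mathbb Z^I\cap[-d,d]^I.
\end{equation}

Let $N$ be the boundary of the cube $[-d,d]^I$, which is a $k$-sphere. By the choice of $S$, the assignment $j\mapsto a(j)y$ extends to a map $f:N\to Z_S(G)$ sending each unit cube into a box. The maps $p\circ f$ and $y^{-1}\ell|_N$ are at distance at most $D_0+D+1$, and the image of the second is at distance $d$ from $c$. Hence, for large $d$, they are homotopic in $T_I\setminus\{c\}$.

By \eqref{shallow} and Theorem \ref{push}, $f$ is homotopic to a map $f':N\to Z_S^R$. Moreover, the image under $p$ of the homotopy stays at distance at least
$$d-D_0-D\big(1+(k+1)\lceil(k+2)\log_2d\rceil\big)$$
from $c$. This is positive for large $d$. Thus $p\circ f'$ is homotopic to $y^{-1}\ell|_N$ in $T_I\setminus\{c\}$.

Finally, $c$ is the center of a top-dimensional cell of the contractible complex $T_I$. So
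$$\widetilde H_k(T_I\setminus\{c\};\Lambda)\cong H_{k+1}(T_I,T_I\setminus\{c\};\Lambda)\cong\Lambda,$$
and the sphere $y^{-1}\ell|_N$, which bounds an embedded cube centered at $c$, represents a generator. Since $p$ maps $Z_{S'}^{R'}$ into $T_I\setminus\{c\}$, the class of $f'$ has nonzero image under \eqref{nonzero}. This proves the claim, and completes the proof of Theorem \ref{B}. \hfill$\blacksquare$

\subsection*{Proof of Corollary \ref{C}}
Let $\Delta=\SL_2(\mathcal O)$, where $\mathcal O\subset\mathbb F_2(t)$ is the ring of functions with poles only at $k+1$ given places. Then $\Delta$ is a non-uniform lattice in the product of the corresponding $k+1$ local groups, which act faithfully on their Bruhat--Tits trees. By strong approximation, its projections to proper subproducts are dense.

For every $I\subset[n]$ with $|I|=k+1$, take a copy $\Delta^I$ of $\Delta$ and label its $k+1$ trees by the elements of $I$. Let $Y_i$ be the $1$-skeleton of the product of all trees labelled $i$, and let $T_i$ be the universal cover of $Y_i$. The group $\Gamma_0=\prod_I\Delta^I$ acts on $Y_1\times\dots\times Y_n$. Let $\Gamma$ be the group of all lifts of elements of $\Gamma_0$ to $T_1\times\dots\times T_n$.

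The actions of $\Gamma$ and $\Gamma_0$ have the same quotient and isomorphic vertex stabilizers. Hence these stabilizers are finite, and the sum of the inverses of their orders over the vertex orbits converges. So $\Gamma$ is a lattice in $\prod_i\Aut(T_i)$ (see \cite[Chapter 1]{BL01}). It acts cocompactly on $T_J$ if and only if $J$ contains none of the sets $I$, that is, if and only if $|J|\leq k$. By Theorem \ref{B}, the finiteness length of $\Gamma$ is $k$.

If $J$ is a nonempty proper subset of $[n]$, then some $I$ meets $J$ without being contained in it. The image of $\Delta^I$ in $\prod_{i\in J}\Aut(Y_i)$ is then non-discrete. Since the image of $\Gamma$ in $\prod_{i\in J}\Aut(T_i)$ contains all lifts of these automorphisms, it is non-discrete as well. \hfill$\blacksquare$

\end{document}
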